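\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\FAut}{\operatorname{FAut}}
\newcommand{\St}{\operatorname{St}}

\begin{document}

\title[Undecidability of Spherical Transitivity and Conjugacy]{Undecidability of Spherical Transitivity and Conjugacy for Finite-State Tree Automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for each $d \ge 3$, no algorithm decides whether a finite-state automorphism of the $d$-regular rooted tree is spherically transitive. This answers a question of Grigorchuk, Nekrashevych and Sushchanskii; for $d = 2$ an algorithm is known. More precisely, we determine all permutation groups $P$ such that the problem is decidable for automorphisms with labels in $P$. Further, for each $d \ge 2$, we show that spherical transitivity is undecidable for groups generated by two finite-state automorphisms. We also show that conjugacy of finite-state automorphisms is undecidable, both in the full automorphism group of the tree and in the group of all finite-state automorphisms.
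\end{abstract}

\maketitle

\section{Introduction}

An invertible finite automaton over an alphabet of $d$ letters, together with an initial state, defines an automorphism of the $d$-regular rooted tree $T$. Such automorphisms are called finite-state, and they form a subgroup $\FAut(T)$ of $\Aut(T)$. They generate many of the best known self-similar and branch groups (see \cite{GNS, GS, Nek}). Since an automaton is a finite object, one may ask which properties of the automorphism can be computed from it. Equality is decidable. On the other hand, \v{S}uni\'c and Ventura \cite{SV} found automaton groups with undecidable conjugacy problem, and the order problem was shown to be undecidable by Gillibert \cite{Gil} and by Bartholdi and Mitrofanov \cite{BM}.

An automorphism of $T$ is spherically transitive if it permutes each level of $T$ in a single cycle. Equivalently, it acts minimally on the boundary of $T$, or it acts ergodically for the uniform measure, or it is conjugate in $\Aut(T)$ to the adding machine \cite{Gaw, GNS}. Grigorchuk, Nekrashevych and Sushchanskii \cite[Section 7.2]{GNS} asked whether this property can be decided from the automaton. Steinberg \cite{Ste} gave a partial solution. His algorithm applies when all the permutations of the alphabet used by the automaton are powers of one $d$-cycle, which covers the binary tree. Transitivity is also decidable for bounded automata \cite{BBSZ, BW}; see \cite{Bar} for recent work on their orbits.

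Conjugacy with the adding machine is a special case of the conjugacy problem for finite-state automorphisms. This problem has two forms, according as the conjugator is sought in $\Aut(T)$ or in $\FAut(T)$. Bondarenko, Bondarenko, Sidki and Zapata \cite{BBSZ} solved both for a class of automorphisms that includes the bounded ones. To our knowledge, neither form has been settled in general. The examples of \cite{SV} do not settle them, since there the conjugator has to lie in a prescribed finitely generated group.

Our starting point is an idea of Saha and Krishna \cite{SK}. In their non-contracting groups, the product of all first-level sections of a word has twice the exponent sum of the word, although no single section is longer than the word \cite[Remark 4.1]{SK}. They iterate this doubling to compute the rigid stabilizers and the rigid kernel. For an automorphism that is transitive on a level, the product of all its sections at that level, taken along the cycle, is its first return map. So the same mechanism makes exponents grow from one return map to the next, and we use it to increase a counter. Total exponent sums evolve by a fixed linear rule and cannot carry a computation; this is what makes Steinberg's algorithm work. We therefore place the counters inside a commutator, whose other entry stores an instruction and selects the multiplier. Storing the counters of a Minsky machine as exponents is due to Bartholdi and Mitrofanov \cite{BM}, and commutators serve as logical gates in \cite{BM, WW}. The additional difficulty here is that every vertex of a level lies on the orbit, so that all unwanted sections have to cancel.

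In Section \ref{sim}, we show that products of sections simulate a two-counter machine on any regular rooted tree (cf. Proposition \ref{step}). In Section \ref{trans}, we consider automata whose permutations lie in a given group $P \le S_d$. We prove that spherical transitivity is decidable for them if and only if the $d$-cycles in $P$ form a union of cosets of the commutator subgroup $P'$ (cf. Theorem \ref{dich}). Consequently, the unrestricted problem is undecidable for every $d \ge 3$ (cf. Corollary \ref{sym}). For groups with two finite-state generators it is undecidable on the binary tree as well (cf. Theorem \ref{two}). Finally, in Section \ref{conj}, we prove for every $d \ge 2$ that conjugacy is undecidable in $\Aut(T)$ (cf. Theorem \ref{conj_aut}) and in $\FAut(T)$ (cf. Theorem \ref{conj_faut}).

Thus, the transitivity problem for an initial automaton and both conjugacy problems are settled for every size of the alphabet. We do not settle the companion problem of deciding whether the group generated by \emph{all} the states of an automaton is spherically transitive.

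\section{Preliminaries}

This section sets up the notation and collects the facts on return maps and counter machines that are needed later. General references are \cite{GNS, Nek}.

Let $d \ge 2$ and $X = \{0, \ldots, d-1\}$. The tree $T$ has the vertex set $X^*$, and its $n$-th level is $X^n$. The identity of $\Aut(T)$ is $e$. Products are read from left to right, so that $gh(v) = h(g(v))$. We put $g^h = h^{-1}gh$ and $[g,h] = g^{-1}g^h$. The \textit{section} $g|_v$ is defined by $g(vw) = g(v)\,g|_v(w)$, and it satisfies
$$(gh)|_v = g|_v\, h|_{g(v)}, \qquad g^{-1}|_{g(v)} = (g|_v)^{-1}.$$
We write $\lambda_g \in S_d$ for the permutation of $X$ induced by $g$. The permutations $\lambda_{g|_v}$, for $v \in X^*$, are the \textit{labels} of $g$. A permutation of $X$ is also regarded as the automorphism that changes only the first letter of a word. The pointwise stabilizer of $X^n$ in $\Aut(T)$ is denoted by $\St(n)$. A subgroup of $\Aut(T)$ is \textit{spherically transitive} if it is transitive on every level, and an element is spherically transitive if the cyclic group generated by it is.

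An automorphism is \textit{finite-state} if it has finitely many sections. It is given to an algorithm by an automaton, i.e., by a finite list of states with their permutations of $X$ and their first-level sections. Automata for products and inverses can be computed. For $P \le S_d$, we write $\FAut_P(T)$ for the group of finite-state automorphisms with all labels in $P$.

We identify the vertex $x_0 \cdots x_{n-1} \in X^n$ with the integer $\sum_i x_i d^i$, and we add such integers modulo $d^n$. Let $\rho$ be the $d$-cycle $x \mapsto x+1$. Let $\tau_n$ be the automorphism that acts on $X^n$ by $v \mapsto v+1$ and has trivial sections at level $n$. Then $\tau_1 = \rho$, and all labels of $\tau_n$ are powers of $\rho$. The element of $\St(n)$ with the section $f_v$ at each $v \in X^n$ is written $(f_0, \ldots, f_{d^n-1})_n$ or $(f_v)_n$; the subscript is omitted when $n = 1$. If only the section at $v$ is nontrivial and it equals $f$, we write $v * f$. A direct computation gives
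\begin{equation}\label{conjugation}
g = (g_v)_n,\quad m = (f_v)_n\,\tau_n^r \quad \Longrightarrow \quad g^m \in \St(n) \ \text{ and } \ g^m|_{v+r} = g_v^{f_v}.
\end{equation}

For $f \in \Aut(T)$, put $A_n(f) = (e, \ldots, e, f)_n\,\tau_n$ for $n \ge 1$, and $A_0(f) = f$. Then
\begin{equation}\label{odometer}
A_n(A_{n'}(f)) = A_{n+n'}(f), \qquad A_n(f)^{d^n} = (f, \ldots, f)_n, \qquad A_n(f^z) = A_n(f)^{(z, \ldots, z)_n}.
\end{equation}
The \textit{adding machine} is the automorphism $a$ defined by $a = A_1(a)$. Note that $a = A_n(a)$ for all $n$.

\begin{remark}\label{system}
Let $\rho \in P$. Consider finitely many unknowns, each with one equation of the form $z = (f_v)_n\,\tau_n^r$, where $n \ge 1$ and $r$ may depend on $z$. Suppose each $f_v$ is an unknown, the inverse of an unknown, or a given element of $\FAut_P(T)$. The equations determine the actions on each level from the actions on the earlier levels, so they have a unique solution. Up to inversion, a section of an unknown is either a section of a given element, or a section of some unknown at a vertex above the level used in its equation. Hence the solution lies in $\FAut_P(T)$.
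\end{remark}

\begin{remark}\label{descent}
Let $G \le \Aut(T)$ be transitive on $X^n$, and put
$$G_{(n)} = \{g|_{0^n} : g \in G,\ g(0^n) = 0^n\}.$$
The orbits of $G$ on $X^{n+N}$ are in bijection with the orbits of $G_{(n)}$ on $X^N$. In particular, writing $o_N(f)$ for the number of orbits of $\langle f \rangle$ on $X^N$, we have $o_{n+N}(A_n(f)) = o_N(f)$.
\end{remark}

For $u \in \St(n)$, we define the \textit{product of sections}
$$\Pi_n(u) = u|_0\, u|_1 \cdots u|_{d^n-1}.$$

\begin{lemma}\label{return}
Let $u \in \St(n)$, $f \in \Aut(T)$ and $g = uA_n(f)$. For $0 \le v < d^n$, put $z_v = u|_0 \cdots u|_{v-1}$, where $z_0 = e$. Then the following hold.
\begin{enumerate}
\item[(i)] The element $g^{d^n}$ fixes $0^n$, and its section there is $\Pi_n(u)f$.
\item[(ii)] For $z = (z_v)_n$, we have $zgz^{-1} = A_n(\Pi_n(u)f)$. If $u$ is finite-state, then so is $z$.
\item[(iii)] Let $H \subseteq \St(n)$ and $G = \langle g, H \rangle$. Then $G_{(n)}$ is generated by $\Pi_n(u)f$ and the elements $z_v\, h|_v\, z_v^{-1}$, for $h \in H$ and $v \in X^n$.
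\end{enumerate}
\end{lemma}

\begin{proof}
The element $g$ acts on $X^n$ by $v \mapsto v+1$. Its section at $v$ is $u|_v$ for $v < d^n-1$, and $u|_v f$ for $v = d^n-1$. Thus $g^v|_{0^n} = z_v$ for $0 \le v < d^n$, and (i) follows. The section of $zgz^{-1}$ at $v$ is $z_v\, g|_v\, z_{v+1}^{-1}$, with $v+1$ taken modulo $d^n$. This is $e$ for $v < d^n-1$ and $\Pi_n(u)f$ for $v = d^n-1$, which gives (ii). By Schreier's lemma, the stabilizer of $0^n$ in $G$ is generated by $g^{d^n}$ and the elements $g^v h g^{-v}$, for $h \in H$ and $0 \le v < d^n$. Taking their sections at $0^n$, we get (iii).
\end{proof}

A \textit{two-counter machine} consists of a finite set $Q$ of instructions. A \textit{configuration} is a triple $(q,i,j)$, where $q \in Q$ and the integers $i, j \ge 0$ are the values of the first and the second counter. Each instruction has one of the following types, where $\epsilon \in \{1,2\}$ and $q', q'' \in Q$.
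\begin{itemize}
\item $\mathrm{inc}_\epsilon(q')$: add $1$ to counter $\epsilon$ and pass to $q'$.
\item $\mathrm{dec}_\epsilon(q')$: subtract $1$ from counter $\epsilon$ and pass to $q'$. There is no successor if this counter is $0$.
\item $\mathrm{test}_\epsilon(q',q'')$: pass to $q'$ if counter $\epsilon$ is positive, and to $q''$ if it is $0$.
\item $\mathrm{halt}$: there is no successor.
\end{itemize}
The \textit{run} from a configuration $\kappa$ is the maximal sequence $\kappa = \kappa_0, \kappa_1, \ldots$ of successive configurations. A configuration $(q,0,0)$ with $q$ of type $\mathrm{halt}$ is called \textit{terminal}. We call $\kappa$ \textit{admissible} if its run is infinite or ends in a terminal configuration. The successor of an admissible configuration is admissible.

\begin{theorem}[{\cite[Chapter 14]{Min}}]\label{minsky}
There are a two-counter machine, having instructions of both types $\mathrm{dec}_1$ and $\mathrm{dec}_2$, and a computable sequence $(\kappa^{(\nu)})_{\nu \ge 1}$ of admissible configurations such that
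$$E = \{\nu : \text{the run from } \kappa^{(\nu)} \text{ is finite}\}$$
is a complete recursively enumerable set. In particular, $E$ is undecidable.
\end{theorem}

To pass from the machines of \cite{Min} to this form, split each conditional decrement into a test followed by a decrement, and let the machine empty both counters before it halts. We fix the machine of Theorem \ref{minsky} for the rest of the paper.

\section{Simulation of Counter Machines}\label{sim}

In this section, we attach a finite-state automorphism $u(\kappa)$ to each configuration $\kappa$, in such a way that taking products of sections performs one step of the machine.

The construction depends on a group $P \le S_d$ containing $\rho$, two elements $\alpha, \beta \in \FAut_P(T)$, and a vertex $\omega \in X^*$. These will be chosen in the applications. We write $\widehat{f} = \omega * f$. The map $f \mapsto \widehat{f}$ is an injective homomorphism, and it is the identity map when $\omega$ is empty.

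We define automorphisms $b, c, b_1, b_2, c_1, c_2$ and $m_q, p_q$ ($q \in Q$) by a simultaneous recursion. Put $\alpha_1 = (\alpha, e, \ldots, e)$ and
$$b_1 = (\widehat{b}, e, \ldots, e), \qquad b_2 = A_1(\widehat{b}), \qquad c_1 = (\widehat{c}, e, \ldots, e), \qquad c_2 = A_1(\widehat{c}).$$
The following table defines $p_q$, together with a word $\eta_q(k,l)$ that depends on two integers $k$ and $l$.
$$\renewcommand{\arraystretch}{1.35}
\begin{array}{l|l|l}
\text{type of } q & \eta_q(k,l) & p_q\\ \hline
\mathrm{inc}_1(q') & (b_1^k)^d\, c_1^l & (\widehat{m}_{q'}, e, \ldots, e)\\
\mathrm{inc}_2(q') & b_1^k\, (c_1^l)^d & (\widehat{m}_{q'}, e, \ldots, e)\\
\mathrm{dec}_1(q') & b_2^k\, c_1^l & (\widehat{m}_{q'}, e, \ldots, e)\\
\mathrm{dec}_2(q') & b_1^k\, c_2^l & (\widehat{m}_{q'}, e, \ldots, e)\\
\mathrm{test}_1(q',q'') & \rho^{-k}\, b_1^k\, c_1^l\, \rho^{k} & (\widehat{m}_{q'}, \widehat{m}_{q''}, e, \ldots, e)\\
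\mathrm{test}_2(q',q'') & \rho^{-l}\, b_1^k\, c_1^l\, \rho^{l} & (\widehat{m}_{q'}, \widehat{m}_{q''}, e, \ldots, e)\\
\mathrm{halt} & \alpha_1^k & (\beta, e, \ldots, e)
\end{array}$$

By a \textit{factor} we mean a pair $(y,y')$ of symbols of which at least one is $e$. Its \textit{value} at $(k,l)$ is $y^k (y')^l$. Its \textit{inverse} is the factor $(y^{-1}, (y')^{-1})$, whose value is the inverse of that of $(y,y')$. The table presents $\eta_q(k,l)$ as the product of the values of a sequence of factors $\varphi_1, \ldots, \varphi_t$ that depends only on $q$. For example, in the first row this sequence consists of $d$ copies of $(b_1,e)$ followed by $(e,c_1)$. In the sixth row it is $(e,\rho^{-1}), (b_1,e), (e,c_1), (e,\rho)$. We call
$$\varphi_t^{-1}, \ldots, \varphi_1^{-1}, \varphi_1, \ldots, \varphi_t$$
the \textit{block} of $q$.

Write the blocks of all the instructions one after another, and denote the resulting list by $(y_v, y_v')$, $0 \le v < r$. Choose $L \ge 1$ with $d^L \ge 2r$, and put $y_v = y_v' = e$ for $r \le v < d^L$. The remaining equations are
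$$b = (y_v)_L, \qquad c = (y'_v)_L, \qquad m_q = (f_{q,v})_L\,\tau_L^r,$$
where $f_{q,v} = p_q$ if the position $v$ lies in the second half of the block of $q$, and $f_{q,v} = e$ otherwise.

If $\omega$ is nonempty, regard $\widehat{b}$, $\widehat{c}$ and $\widehat{m}_q$ as further unknowns. By Remark \ref{system}, all these automorphisms are well defined and lie in $\FAut_P(T)$. For a configuration $\kappa = (q,i,j)$, we set
$$u(\kappa) = \big[\,b^{d^i} c^{d^j},\ m_q\,\big].$$

\begin{lemma}\label{emit}
Let $k, l$ be integers, $q \in Q$ and $u = [b^kc^l, m_q]$. Then $u \in \St(L)$, and $u|_v = (y_v^k (y'_v)^l)^{-1}$ for $0 \le v < r$. Moreover,
$$\Pi_L(u) = [\eta_q(k,l), p_q].$$
\end{lemma}

\begin{proof}
Let $\xi = b^kc^l$. Then $\xi = (\xi_v)_L$, where $\xi_v = y_v^k (y'_v)^l$ is the value of the $v$-th factor; in particular, $\xi_v = e$ for $v \ge r$. By Equation (\ref{conjugation}), $\xi^{m_q}$ lies in $\St(L)$, has the section $\xi_v^{f_{q,v}}$ at $v+r$ for $0 \le v < r$, and has trivial sections at the other vertices of $X^L$. Since $d^L \ge 2r$, the nontrivial sections of $\xi^{-1}$ and $\xi^{m_q}$ occur at disjoint sets of vertices. Hence $u = \xi^{-1}\xi^{m_q}$ has the stated sections, and
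$$\Pi_L(u) = \big(\xi_0^{-1} \cdots \xi_{r-1}^{-1}\big)\,\big(\xi_0^{f_{q,0}} \cdots \xi_{r-1}^{f_{q,r-1}}\big).$$

Consider a block whose second half has the values $\zeta_1, \ldots, \zeta_t$. Its contribution to the first bracket is $\zeta_t \cdots \zeta_1 \zeta_1^{-1} \cdots \zeta_t^{-1} = e$. If it is the block of an instruction other than $q$, its contribution to the second bracket is $\zeta_t^{-1} \cdots \zeta_1^{-1} \zeta_1 \cdots \zeta_t = e$. The block of $q$ contributes
$$\zeta_t^{-1} \cdots \zeta_1^{-1}\, \zeta_1^{p_q} \cdots \zeta_t^{p_q} = \eta_q(k,l)^{-1}\,\eta_q(k,l)^{p_q}$$
to the second bracket. This proves the formula.
\end{proof}

\begin{remark}
The rows $\mathrm{inc}_1$ and $\mathrm{inc}_2$ are where the multiplication of exponent sums from \cite{SK} enters. No section of $b^k$ at level $L$ has an exponent larger than $|k|$ in absolute value, yet $d$ consecutive sections multiply to $b_1^{dk}$.
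\end{remark}

\begin{proposition}\label{step}
Let $\kappa$ be an admissible configuration. Then $u(\kappa) \in \St(L)$ and $\Pi_L(u(\kappa)) \in \St(1)$. Further, the element $u^+(\kappa) = \Pi_1(\Pi_L(u(\kappa)))$ is given by
$$u^+(\kappa) = \begin{cases} \omega * u(\kappa') & \text{if } \kappa \text{ has the successor } \kappa',\\ [\alpha,\beta] & \text{if } \kappa \text{ is terminal.}\end{cases}$$
\end{proposition}

\begin{proof}
Let $\kappa = (q,i,j)$, $k = d^i$, $l = d^j$ and $\eta = \eta_q(k,l)$. By Lemma \ref{emit}, $u(\kappa) \in \St(L)$ and $\Pi_L(u(\kappa)) = [\eta, p_q]$. We always have $p_q \in \St(1)$. In each case below $\eta \in \St(1)$ too, so the commutator is computed coordinatewise. It suffices to check that one coordinate has the asserted value and the others are trivial.

Case 1: $q$ has the type $\mathrm{inc}_1(q')$. Then $\eta = (\omega * (b^{dk}c^l), e, \ldots, e)$. The coordinate $0$ of $[\eta,p_q]$ is $\omega * [b^{dk}c^l, m_{q'}] = \omega * u(q', i+1, j)$, and the others are trivial. For the type $\mathrm{inc}_2(q')$, we get $\omega * [b^kc^{dl}, m_{q'}]$ in the same way.

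Case 2: $q$ has the type $\mathrm{dec}_1(q')$. Since $\kappa$ is admissible, $i \ge 1$ and so $d$ divides $k$. By Equation (\ref{odometer}), $b_2^k$ lies in $\St(1)$ and all its first-level sections equal $\omega * b^{k/d}$. Thus $\eta|_0 = \omega * (b^{k/d}c^l)$. As $p_q$ is trivial outside the coordinate $0$, so is $[\eta,p_q]$, and its coordinate $0$ is $\omega * u(q', i-1, j)$. For the type $\mathrm{dec}_2(q')$, we have $\eta|_0 = \omega * (b^kc^{l/d})$, and the rest is the same.

Case 3: $q$ has the type $\mathrm{test}_1(q',q'')$. By Equation (\ref{conjugation}), $\eta$ has the section $\omega * (b^kc^l)$ at the letter $k \bmod d$, and trivial sections at the other letters. This letter is $0$ if $i > 0$, and it is $1$ if $i = 0$. The corresponding coordinate of $[\eta,p_q]$ is $\omega * u(q',i,j)$ or $\omega * u(q'',i,j)$, respectively, and the others are trivial. For the type $\mathrm{test}_2(q',q'')$, the letter is $l \bmod d$.

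Case 4: $q$ has the type $\mathrm{halt}$. Since $\kappa$ is admissible, it is terminal, so that $k = 1$. Hence $[\eta,p_q] = ([\alpha,\beta], e, \ldots, e)$.
\end{proof}

We write $f \approx g$ if $f^z = g$ for some $z \in \FAut(T)$. By Equation (\ref{odometer}), $f \approx g$ implies $A_n(f) \approx A_n(g)$.

\begin{corollary}\label{macro}
Let $\kappa$ be admissible, $f \in \Aut(T)$ and $g = u(\kappa)A_{L+1}(f)$. Then $g \approx A_{L+1}(u^+(\kappa)f)$. Moreover, $g^{d^{L+1}}$ fixes $0^{L+1}$, and its section there is $u^+(\kappa)f$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{return}(i) and (ii) first to $g = u(\kappa)A_L(A_1(f))$, and then to $\Pi_L(u(\kappa))A_1(f)$.
\end{proof}

\section{Spherical Transitivity}\label{trans}

In this section, we determine when spherical transitivity is decidable in $\FAut_P(T)$. We then show that, for groups with two generators, it is undecidable even when $P = \langle \rho \rangle$.

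We begin by following a whole run of the machine.

\begin{lemma}\label{run}
Suppose that $\omega$ is empty. Let $\kappa$ be admissible, with the run $\kappa_0, \kappa_1, \ldots$, and let $g = u(\kappa)a$.
\begin{enumerate}
\item[(i)] If $\kappa_t$ is defined and $N = t(L+1)$, then $g \approx A_N(u(\kappa_t)a)$. Moreover, $g^{d^N}$ fixes $0^N$, and its section there is $u(\kappa_t)a$.
\item[(ii)] If the run is infinite, then $g$ is spherically transitive.
\item[(iii)] If the run ends in $\kappa_t$, then $g \approx A_{(t+1)(L+1)}([\alpha,\beta]a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $a = A_{L+1}(a)$, statements (i) and (iii) follow by induction from Proposition \ref{step} and Corollary \ref{macro}. Every element $A_N(f)$ is transitive on $X^N$. So, if the run is infinite, then by (i) the element $g$ is transitive on arbitrarily deep levels, and hence on all levels.
\end{proof}

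The first part of the next theorem is proved by the method of Steinberg \cite{Ste}. The second part shows that the method reaches every decidable case.

\begin{theorem}\label{dich}
Let $P \le S_d$, and let $C$ be the set of $d$-cycles in $P$.
\begin{enumerate}
\item[(i)] If $C$ is a union of cosets of $P'$ (possibly empty), then there is an algorithm that decides whether an element of $\FAut_P(T)$ is spherically transitive.
\item[(ii)] Otherwise, this problem is $\Pi^0_1$-complete, and so it is undecidable. In fact, it is undecidable for words in the generators of one finitely generated subgroup of $\FAut_P(T)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) For $f \in \FAut_P(T)$ and $n \ge 0$, let $\theta_n(f)$ be the image of $\prod_{v \in X^n} \lambda_{f|_v}$ in the abelian group $P/P'$. Suppose $g \in \FAut_P(T)$ is transitive on $X^n$. By Remark \ref{descent}, $g$ is transitive on $X^{n+1}$ if and only if $g^{d^n}|_{0^n}$ induces a $d$-cycle on $X$. This section is the product, in some order, of all the sections of $g$ at level $n$. Hence the permutation that it induces lies in the coset $\theta_n(g)$. By the hypothesis on $C$, it follows that $g$ is spherically transitive if and only if $\theta_n(g) \subseteq C$ for all $n \ge 0$.

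Let $S$ be the set of states of an automaton for $g$. Since $\theta_{n+1}(f) = \prod_{x \in X}\theta_n(f|_x)$, the tuple $(\theta_n(f))_{f \in S}$ determines the next such tuple. These tuples lie in the finite set $(P/P')^S$. So it suffices to compute them until one is repeated.

(ii) Transitivity on a given level can be checked, so the problem is in $\Pi^0_1$. By hypothesis, there are $\rho_0 \in C$ and commutators $\gamma_1, \ldots, \gamma_t$ of elements of $P$ such that $\gamma_t \cdots \gamma_1\rho_0 \notin C$. Take such a product with $t$ minimal, and write $\gamma_t = [\alpha,\beta]$ with $\alpha, \beta \in P$. Then $\gamma_{t-1} \cdots \gamma_1\rho_0$ is a $d$-cycle. After renaming the letters, we may assume that it is $\rho$. Thus $\rho \in P$, and $[\alpha,\beta]\rho$ is not a $d$-cycle.

Apply the construction of Section \ref{sim} with these $\alpha, \beta$ and with $\omega$ empty. Put $g_\nu = u(\kappa^{(\nu)})a$. This is a word in $a, b, c$ and the $m_q$ that can be computed from $\nu$. If $\nu \notin E$, then $g_\nu$ is spherically transitive by Lemma \ref{run}(ii). If $\nu \in E$, then $g_\nu \approx A_N([\alpha,\beta]a)$ for some $N$, by Lemma \ref{run}(iii). By Remark \ref{descent},
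$$o_{N+1}(g_\nu) = o_1([\alpha,\beta]a) = o_1([\alpha,\beta]\rho) > 1.$$
Hence $g_\nu$ is spherically transitive if and only if $\nu \notin E$. The result follows from Theorem \ref{minsky}.
\end{proof}

\begin{corollary}\label{sym}
Spherical transitivity of a finite-state automorphism of the $d$-regular rooted tree is decidable if and only if $d = 2$. Further, if $d$ is prime and $P \le S_d$ is transitive, then the problem is decidable in $\FAut_P(T)$ if and only if $P$ is cyclic of order $d$.
\end{corollary}

\begin{proof}
If $P$ is abelian, then Theorem \ref{dich}(i) applies. Suppose that $P$ is primitive and non-abelian, and contains a $d$-cycle $\rho_0$. Then $P'$ is a nontrivial normal subgroup of a primitive group, so it is transitive. Hence there is $\gamma \in P'$ with $\gamma(0) = \rho_0^{-1}(0)$. The permutation $\gamma\rho_0$ fixes $0$, so Theorem \ref{dich}(ii) applies. This covers $P = S_d$ for $d \ge 3$. It also covers all non-abelian transitive groups of prime degree $d$, since these are primitive and contain a $d$-cycle. An abelian transitive group of prime degree $d$ is cyclic of order $d$.
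\end{proof}

In view of the equivalences recalled in the introduction, minimality and ergodicity of the boundary action of a finite-state automorphism are also undecidable for $d \ge 3$.

We now turn to groups with two generators. Let $d \ge 2$ be arbitrary, and apply the construction of Section \ref{sim} with
\begin{equation}\label{data}
P = \langle \rho \rangle, \qquad \alpha = (\rho, e, \ldots, e), \qquad \beta = \rho,
\end{equation}
and with $\omega$ the word of length two whose letters are $0$ and $d-1$, in this order. By Equation (\ref{conjugation}), $[\alpha,\beta] = (\rho^{-1}, \rho, e, \ldots, e)$. Define $s, s_1, h, h_1$ by
$$s = A_{L+1}(s_1), \quad s_1 = (A_1(s), \rho^{-1}, e, \ldots, e), \qquad h = 0^{L+1} * h_1, \quad h_1 = A_1(0 * h).$$
They lie in $\FAut_P(T)$ by Remark \ref{system}, on taking $A_1(s)$ and $0*h$ as further unknowns. Observe that $((d-1) * f)A_1(s) = A_1(fs)$ and $\rho^{-1}A_1(s) = 0 * s$. Hence, for admissible $\kappa$, Proposition \ref{step} gives
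\begin{equation}\label{w}
u^+(\kappa)s_1 = \begin{cases} (A_1(u(\kappa')s), \rho^{-1}, e, \ldots, e) & \text{if } \kappa \text{ has the successor } \kappa',\\ (0 * s, e, \ldots, e) & \text{if } \kappa \text{ is terminal.} \end{cases}
\end{equation}

\begin{theorem}\label{two}
Let $d \ge 2$. No algorithm decides whether two given finite-state automorphisms generate a spherically transitive group, even if all their labels are powers of $\rho$.
\end{theorem}

\begin{proof}
For admissible $\kappa$, let $G(\kappa) = \langle u(\kappa)s, h \rangle$ and $w = u^+(\kappa)s_1$. We descend the tree using Lemma \ref{return}(iii); at each use, the group in question is transitive on the level considered.

We have $s = A_L(A_1(s_1))$, and the only nontrivial section of $h$ at level $L$ is at $0^L$. Thus
$$G(\kappa)_{(L)} = \langle \Pi_L(u(\kappa))A_1(s_1),\ 0 * h_1 \rangle.$$
Since $\Pi_L(u(\kappa)) \in \St(1)$, a second use gives $G(\kappa)_{(L+1)} = \langle w, h_1 \rangle$. By Equation (\ref{w}), $w \in \St(1)$. A third use, with $g = h_1 = A_1(0*h)$ and $H = \{w\}$, gives
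$$G(\kappa)_{(L+2)} = \langle 0 * h,\ w|_0, \ldots, w|_{d-1} \rangle.$$

If $\kappa$ is terminal, this group is $\langle 0 * h, 0 * s \rangle \le \St(1)$. By Remark \ref{descent}, $G(\kappa)$ is then not transitive on $X^{L+3}$.

If $\kappa$ has the successor $\kappa'$, this group is generated by $0*h$, $A_1(u(\kappa')s)$ and $\rho$. Equivalently, it is generated by $\rho = A_1(e)$ and the two elements $0*h$ and $(d-1) * (u(\kappa')s)$ of $\St(1)$. A fourth use shows that $G(\kappa)$ is transitive on $X^{L+3}$ and that $G(\kappa)_{(L+3)} = G(\kappa')$. Hence $G(\kappa)$ is transitive on $X^{L+3+N}$ if and only if $G(\kappa')$ is transitive on $X^N$.

By induction along the run, $G(\kappa^{(\nu)})$ is spherically transitive if and only if $\nu \notin E$.
\end{proof}

\section{Conjugacy Problems}\label{conj}

In this section, we prove that both conjugacy problems are undecidable on every regular rooted tree. For $d \ge 3$, the next theorem already follows from Corollary \ref{sym}, on testing conjugacy with the adding machine. The proof below includes the binary tree.

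\begin{theorem}\label{conj_aut}
Let $d \ge 2$. There is $s \in \FAut(T)$ such that no algorithm decides whether a given finite-state automorphism is conjugate to $s$ in $\Aut(T)$.
\end{theorem}

\begin{proof}
We keep the data (\ref{data}), the vertex $\omega$ and the elements $s, s_1$ used for Theorem \ref{two}. For $f \in \Aut(T)$, put
$$B(f) = A_{L+1}\big((A_1(f), \rho^{-1}, e, \ldots, e)\big).$$
Then $B(s) = s$. By Equation (\ref{odometer}), $B$ sends conjugate elements to conjugate elements. The action of $B(f)$ on $X^{N+L+3}$ depends only on the action of $f$ on $X^N$. Moreover, by Remark \ref{descent},
\begin{equation}\label{count}
o_{N+L+3}(B(f)) = o_N(f) + o_{N+1}(\rho^{-1}) + (d-2)d^{N+1}.
\end{equation}
Let $\kappa$ be admissible, with the run $\kappa_0, \kappa_1, \ldots$, and let $g = u(\kappa)s$. By Corollary \ref{macro} and Equation (\ref{w}), $g$ is conjugate to $B^t(u(\kappa_t)s)$ whenever $\kappa_t$ is defined.

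Suppose that the run is infinite. The elements $B^t(u(\kappa_t)s)$ and $B^t(s) = s$ agree on the level $t(L+3)$. Hence, for each $N$, the closed set
$$\{z \in \Aut(T) : g^z \text{ and } s \text{ agree on } X^N\}$$
is nonempty. These sets are nested and $\Aut(T)$ is compact, so $g$ is conjugate to $s$.

Suppose that the run ends in $\kappa_t$. Then $u(\kappa_t)s$ is conjugate to $A_{L+1}(w)$, where $w = (0*s, e, \ldots, e) \in \St(2)$. Thus
$$o_{L+3}(u(\kappa_t)s) = o_2(w) = d^2, \qquad o_{L+3}(s) = o_2(s_1) = 2 + (d-2)d < d^2.$$
Applying Equation (\ref{count}) $t$ times, we find that $g$ and $s$ have different numbers of orbits on the level $(t+1)(L+3)$. So they are not conjugate.

Therefore, $u(\kappa^{(\nu)})s$ is conjugate to $s$ in $\Aut(T)$ if and only if $\nu \notin E$.
\end{proof}

For conjugacy in $\FAut(T)$, we need to recover the counters from $u(\kappa)$.

\begin{lemma}\label{recover}
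If $u(q,i,j) = u(q',i',j')$, then $i = i'$ and $j = j'$.
\end{lemma}

\begin{proof}
The machine has an instruction of the type $\mathrm{dec}_1$, so $(y_v,y_v') = (b_2,e)$ for some $v < r$. We claim that $b_2$ has infinite order. Suppose that it has the finite order $N$. Since $\lambda_{b_2} = \rho$, the number $N$ is divisible by $d$, and Equation (\ref{odometer}) gives $b^{N/d} = e$. But $b \in \St(L)$ has the section $b_2$ at $v$. Hence $b_2^{N/d} = e$, which is a contradiction.

By Lemma \ref{emit}, the section of $u(q,i,j)$ at $v$ is $b_2^{-d^i}$. So $i$ is determined by $u(q,i,j)$. The same argument with $c$ and $c_2$ shows that $j$ is determined.
\end{proof}

\begin{theorem}\label{conj_faut}
Let $d \ge 2$. No algorithm decides whether a given finite-state automorphism is conjugate to the adding machine in $\FAut(T)$, even if the automorphism is known to be spherically transitive. In particular, the conjugacy problem in $\FAut(T)$ is undecidable.
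\end{theorem}

\begin{proof}
Apply the construction of Section \ref{sim} with $P = \langle \rho \rangle$, $\alpha = \beta = e$ and $\omega$ empty. Let $\kappa$ be admissible, with the run $\kappa_0, \kappa_1, \ldots$, and let $g = u(\kappa)a$. If the run is finite, then $g \approx A_N(a) = a$ for some $N$, by Lemma \ref{run}(iii). Together with Lemma \ref{run}(ii), this shows that $g$ is always spherically transitive.

We claim that, if $g \approx a$, then only finitely many different configurations occur in the run. Let $g = a^z$ with $z$ finite-state. Suppose $\kappa_t$ is defined, and put $N = t(L+1)$ and $v = z^{-1}(0^N)$. Since $a^{d^N} = (a, \ldots, a)_N$, Lemma \ref{run}(i) gives
$$u(\kappa_t)a = g^{d^N}\big|_{0^N} = (z|_v)^{-1}\, a\, z|_v.$$
As $z$ has finitely many sections, $u(\kappa_t)$ takes finitely many values. The claim follows from Lemma \ref{recover}, because $Q$ is finite.

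Now suppose that there is an algorithm as in the statement. Given $\nu$, apply it to $u(\kappa^{(\nu)})a$. If the answer is negative, then the run from $\kappa^{(\nu)}$ is infinite, so $\nu \notin E$. If the answer is positive, follow the run. By the claim, after finitely many steps it either ends or repeats a configuration. In the first case $\nu \in E$, and in the second case $\nu \notin E$. Hence $E$ is decidable, contradicting Theorem \ref{minsky}.
\end{proof}

\end{document}
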